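# Degree growth and regularization of rational surface maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every dominant rational self-map $f$ of a complex projective surface satisfies $\deg f^n\asymp n^\ell\lambda_1^n$ with $\ell\in\{0,1,2\}$. If $\ell>0$, then $f$ preserves a unique fibration, of genus $\ell-1$. This extends the Gizatullin–Diller–Favre theorem to non-invertible maps and proves Silverman's degree growth conjecture in dimension two. We also show that a map with $\lambda_1^2=\lambda_2>1$ and $\ell=0$ is holomorphic on a normal projective model, unless it is a quotient of one of Favre's monomial maps.

## 1. Introduction

Let $f:X\dashrightarrow X$ be a dominant rational map of a smooth complex projective surface, and let $H$ be ample. Put $\deg_Hf^n=f^{n*}H\cdot H$ and $\lambda_1=\lim(\deg_Hf^n)^{1/n}$, and let $\lambda_2$ be the topological degree. Then $\lambda_1^2\ge\lambda_2$. Changing $H$ or the birational model changes the degrees by bounded factors.

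### Previous results

The classical way to understand the degrees is to find an algebraically stable model. Diller and Favre [DF] did this for birational maps. Building on Gizatullin [Gi], they showed that when $\lambda_1=1$ the degrees are bounded, linear or quadratic. In the last two cases there is a unique invariant fibration, of genus $0$ or $1$ respectively.

Non-invertible maps need not have stable models [Fa, BDJ, B1]. Birkett [B1] proved that a skew product of a ruled surface has one if its base map has no superattracting cycle, and that this hypothesis cannot be dropped.

Without using stable models, Boucksom, Favre and Jonsson [BFJ] proved that $\deg_Hf^n\sim c\lambda_1^n$ if $\lambda_1^2>\lambda_2$. This leaves the **resonant** maps, those with
$$\lambda_1^2=\lambda_2>1 .$$
Favre and Jonsson [FJ3] classified the resonant polynomial maps of $\mathbb C^2$. For arbitrary resonant maps, the best result I know is $\lambda_1^n\lesssim\deg_Hf^n\lesssim n^2\lambda_1^n$, the surface case of a recent theorem of Hu [Hu]. Silverman [Si, Conjecture 2] conjectured that for maps of $\mathbb P^2$ the exponent of the polynomial factor is $0$, $1$ or $2$. Hu's theorem leaves its integrality open.

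### New results

We say that $f$ *preserves a fibration* if $h\circ f=\phi\circ h$, where $h:X\dashrightarrow B$ is a dominant map to a smooth curve with irreducible general fibre. The *genus* of the fibration is the geometric genus of that fibre.

Let $\mathcal A$ be $\mathbb G_m^2$ or an abelian surface, and let $\tau:\mathcal A\to\mathcal A$ be an isogeny followed by a translation. We say that $f$ is a *quotient* of $\tau$ if $\pi\circ\tau=f\circ\pi$ for a generically finite Galois map $\pi:\mathcal A\dashrightarrow X$. A monomial map is *irrational* if its matrix has non-real eigenvalues whose ratio is not a root of unity. These are the examples of [Fa].

**Theorem A.** *Let $f$ be resonant and put $\lambda=\lambda_1$. Exactly one of the following holds, with $c>0$.*

- *(0) $\deg_Hf^n\asymp\lambda^n$.*
- *(1) $\deg_Hf^n\sim c\,n\lambda^n$, and $f$ preserves a unique fibration, which has genus $0$.*
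- *(2) $\deg_Hf^n\sim c\,n^2\lambda^n$, and $f$ preserves a unique fibration, which has genus $1$. Moreover, $f$ is a quotient of an endomorphism of an abelian surface.*

**Theorem B.** *In case (0), exactly one of the following holds.*

- *$f$ is birationally conjugate to a finite endomorphism $g$ of a normal projective surface, and $g^*\alpha=\lambda\alpha$ for some ample real class $\alpha$.*
- *$f$ is a quotient of an irrational monomial map.*

The three cases of Theorem A are realized by endomorphisms of $\mathbb P^2$, by $(x^d,xy^d)$, and by $(dx,x+dy)$ on the square of an elliptic curve. Together with [DF] and [BFJ], Theorem A completes the classification.

**Corollary C.** *Every dominant rational self-map of a complex projective surface satisfies $\deg_Hf^n\asymp n^\ell\lambda_1^n$ for some $\ell\in\{0,1,2\}$. If $\ell>0$, it preserves a unique fibration, of genus $\ell-1$. In particular, Silverman's conjecture holds for $\mathbb P^2$.*

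Finite endomorphisms are algebraically stable, and maps in case (2) are finite endomorphisms of finite quotients of abelian surfaces. So [B1, Theorem A] gives the following.

**Corollary D.** *A resonant map with no algebraically stable normal projective model is either a quotient of an irrational monomial map, or a skew product as in (1) whose base map has a superattracting cycle.*

### Method

We construct a nef eigenclass $\theta$ in the Picard–Manin space with $K\cdot\theta\le0$. When $K\cdot\theta=0$, the Galois closures of the iterates are never of general type, and we determine the structure of such maps in §4. When $K\cdot\theta<0$ and $\theta^2=0$, Mori theory gives a fibration. When $K\cdot\theta<0$ and $\theta^2>0$, we construct a holomorphic model in §6. The growth rates of fibred maps are computed in §5.

## 2. Preliminaries

A *model* is a smooth projective surface with a fixed birational map to $X$. A *prime divisor* is an irreducible curve on some model, identified with its strict transforms. It is *exceptional* if it is not a curve on $X$.

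A *Cartier divisor* is an $\mathbb R$-divisor on some model, identified with its pull-backs. Real valuations of $\mathbb C(X)$, always trivial on $\mathbb C$, are linear forms on Cartier divisors. The maximum and minimum of two Cartier divisors with rational coefficients are Cartier. If a prime divisor $E$ is a curve on $Y$, we write $E_Y$ for the corresponding Cartier divisor.

We write $p/Y$ if $p$ is a point on, or infinitely near to, $Y$. The exceptional curve of its blow-up defines a Cartier divisor $e_p$.

We recall the following from [BFJ, §§1–2]. The Picard–Manin space consists of the classes
$$\alpha=\alpha_Y-\sum_{p/Y}a_pe_p,\qquad \alpha_Y\in N^1(Y)_{\mathbb R},\quad \sum a_p^2<\infty .$$
It is independent of $Y$, and its intersection form has signature $(1,\infty)$. A class is *nef* if every $\alpha_Y$ is nef. In that case $a_p\ge0$, and $\alpha_Y\ne0$ unless $\alpha=0$. The nef classes with $\alpha\cdot H=1$ form a weakly compact set. A dominant map of surfaces $\pi:Z\dashrightarrow X$ induces bounded adjoint operators $\pi^*$ and $\pi_*$. They are functorial, preserve nef classes, and satisfy $\pi_*\pi^*=\deg\pi$.

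For a prime divisor $E$ of $Z$, let $m_\pi(E)$ be its ramification index and $r_\pi(E)$ its degree over the prime divisor $\pi(E)$. If $m_\pi(E)>1$, we call $E$ *ramified* and $\pi(E)$ a *branch divisor*. The operator $\pi_*$ acts on Cartier divisors by the norm. We have $\pi^*\pi_*D\ge D$ for $D\geq 0$, and
$$\sum_{\pi(E)=E'}m_\pi(E)r_\pi(E)=\deg\pi,\qquad \operatorname{ord}_{E'}\pi_*D=\sum_{\pi(E)=E'}r_\pi(E)\operatorname{ord}_ED .$$
In particular, for a fixed prime divisor $E$,
$$r_{f^n}(E)\le f^n_*E_Y\cdot H=O(\deg_Hf^n)\quad\text{whenever $f^n(E)$ is a curve on $X$.}\tag{2.1}$$

For nef $\alpha$ define, as in [BFJ],
$$K\cdot\alpha=\sup_YK_Y\cdot\alpha_Y=K_X\cdot\alpha_X+\sum_{p/X}a_p\ \in(-\infty,+\infty].$$
This is additive and weakly lower semicontinuous. Define also
$$\rho_\alpha(E)=\inf_Y\ \alpha\cdot E_Y=\alpha_Y\cdot E_Y-\sum_{p/Y}a_p\operatorname{mult}_pE\ \ge0,$$
where the last expression holds on any model containing $E$. For every effective Cartier divisor $D$,
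$$\alpha\cdot D\ge\sum_E\operatorname{ord}_E(D)\,\rho_\alpha(E).\tag{2.2}$$

**Lemma 2.1.** *Let $\pi:Z\dashrightarrow X$ be dominant. Let $\alpha$ and $\beta$ be nef classes of $X$ and $Z$ respectively, and let $E$ be a prime divisor of $Z$.*

- *(a) $\rho_{\pi^*\alpha}(E)=r_\pi(E)\,\rho_\alpha(\pi(E))$.*
- *(b) $K\cdot\pi_*\beta\le K\cdot\beta-(m_\pi(E)-1)\rho_\beta(E)$.*
- *(c) If $K\cdot\alpha<\infty$ and $\rho_\alpha$ vanishes on all branch divisors, then $K\cdot\pi^*\alpha\le(\deg\pi)\,K\cdot\alpha$.*

*Proof.* Let $Y$ be a model dominating $X$ and containing $E'=\pi(E)$. Let $Z'$ be a model of $Z$ containing $E$ such that $Z'\to Y$ is a morphism, and let $R\ge0$ be its ramification divisor.

(a) Applying (2.2) to $\pi_*E_{Z'}$ gives the inequality $\ge$. For $p/Y$, the effective divisor $\pi^*e_p$ does not contain $E$, so $\pi^*e_p\cdot E_{Z'}\ge0$. Hence $\pi^*\alpha\cdot E_{Z'}\le\pi^*\alpha_Y\cdot E_{Z'}=r_\pi(E)\,\alpha\cdot E'_Y$, which gives $\le$.

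(b) We have $K_Y\cdot\pi_*\beta=(K_{Z'}-R)\cdot\beta_{Z'}$ and $R\ge(m_\pi(E)-1)E_{Z'}$. Take the supremum over $Y$.

(c) By Riemann–Hurwitz,
$$K\cdot\pi^*\alpha_Y=K_{Z'}\cdot\pi^*\alpha_Y\le(\deg\pi)\Big(K\cdot\alpha+\sum_C\alpha\cdot C_Y\Big),$$
where $C$ runs over the branch curves on $Y$. Each term of the sum tends to $0$ as $Y$ increases. Only finitely many branch divisors are curves on $X$. The one created by blowing up $p$, if any, contributes at most $\alpha\cdot e_p=a_p$, and $\sum a_p<\infty$. So the sum tends to $0$ by dominated convergence. Since $\pi^*\alpha_Y\to\pi^*\alpha$, semicontinuity finishes the proof. ∎

## 3. The invariant class

Except in §4, $f$ is resonant and $\lambda=\lambda_1$. We call $f$ *bounded* if $\lambda^{-n}\deg_Hf^n$ is bounded, and *unbounded* otherwise.

Put $T=f^*/\lambda$ and $T^\dagger=f_*/\lambda$. Then $T$ preserves the intersection form and $T^\dagger T=1$. The operator $TT^\dagger$ is the orthogonal projection onto the image of $T$, whose orthogonal complement is negative definite. So $(T^\dagger\alpha)^2\ge\alpha^2$, with equality only if $\alpha=TT^\dagger\alpha$. In particular,
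$$T^\dagger\alpha=\alpha\iff T\alpha=\alpha .\tag{3.1}$$
An *invariant class* is a nonzero nef class satisfying (3.1).

If an invariant class $\theta$ has $\theta^2>0$, then $T$ preserves the definite form $2(\alpha\cdot\theta)^2/\theta^2-\alpha^2$, so $f$ is bounded. Hence if $f$ is unbounded, any two invariant classes have isotropic sum, and so they are proportional.

**Proposition 3.1.** *There is an invariant class $\theta$ with $K\cdot\theta\le0$. If $f$ is bounded, it can be chosen with $\theta^2>0$.*

*Proof.* Put $\alpha_n=(T^\dagger)^nH$. Then $\alpha_n^2\ge H^2$, so $\alpha_n\cdot\alpha_m\ge H^2$ by the Hodge index theorem. In particular $\deg_Hf^n\ge H^2\lambda^n$. Thus $c(s)=\sum s^n\alpha_n\cdot H$ is finite for $0<s<1$ and tends to $\infty$ as $s\to1$.

The nef classes $\beta_s=c(s)^{-1}\sum s^n\alpha_n$ satisfy $\beta_s\cdot H=1$ and $sT^\dagger\beta_s=\beta_s-H/c(s)$. So any weak limit $\theta$ as $s\to1$ is invariant. Lemma 2.1(b) gives $K\cdot\alpha_n\le\lambda^{-n}K\cdot H$, and therefore $K\cdot\theta\le0$ by semicontinuity.

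If $\alpha_n\cdot H\le C$ for all $n$, then $\beta_s^2\ge H^2/C^2$. Self-intersection is weakly upper semicontinuous, so $\theta^2>0$. ∎

Let $\pi_n:Z_n\dashrightarrow X$ be a smooth projective model of the Galois closure of $f^n$.

**Proposition 3.2.** *Let $\theta$ be an invariant class.*

- *(a) If $K\cdot\theta=0$, then no $Z_n$ is of general type.*
- *(b) If $K\cdot\theta<0$, then $\rho_\theta(E)>0$ for some prime divisor $E$ ramified for $f$.*

*Proof.* Lemma 2.1(a) gives
$$\lambda^n\rho_\theta(E)=r_{f^n}(E)\,\rho_\theta(f^nE).\tag{3.2}$$

(a) By Lemma 2.1(b), $\rho_\theta$ vanishes on the ramified divisors of $f^n$. By (3.2), it vanishes on the branch divisors of $f^n$, which are also those of $\pi_n$. Lemma 2.1(c) now gives $K_{Z_n}\cdot\pi_n^*\theta\le0$. A big class has positive intersection with every nonzero nef class, so $K_{Z_n}$ is not big.

(b) Otherwise (3.2) and Lemma 2.1(c) give $\lambda K\cdot\theta\le\lambda^2K\cdot\theta$, which is false. ∎

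The next lemma is a Noether–Fano argument.

**Lemma 3.3.** *A nef class $\theta$ with $\theta^2=0$ and $K\cdot\theta<0$ is proportional to the fibre class of a genus $0$ fibration.*

*Proof.* Put $c=-K\cdot\theta$ and fix $t>6/c$. Choose $Y$ with $t\theta_Y^2<c$. Then $(K_Y+t\theta_Y)\cdot\theta_Y<0$, so $K_Y+t\theta_Y$ is not pseudoeffective. By the cone theorem, it is negative on some $K_Y$-negative extremal ray. If the ray is spanned by a $(-1)$-curve, contract it. The class $K+t\theta$ is again not pseudoeffective on the new model, so we can repeat.

We end on $\mathbb P^2$ or on a ruled surface, with a line or fibre $C$ such that $t\,\theta\cdot C<3$. Taking a pencil of lines in the first case, we get a genus $0$ fibration whose fibre class $F$ satisfies $\varepsilon:=\theta\cdot F<c/2$.

On the corresponding model $B\times\mathbb P^1$, write $\theta=\varepsilon S+uF-\sum a_pe_p$, where $S=[B\times\mathrm{pt}]$. Since $F-e_p$ is effective, $a_p\le\varepsilon$. So $2\varepsilon u=\sum a_p^2\le\varepsilon\sum a_p$. If $\varepsilon>0$, then
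$$K\cdot\theta=(2g(B)-2)\varepsilon-2u+\sum a_p\ge-2\varepsilon>-c,$$
a contradiction. Thus $\theta\cdot F=0$, and $\theta$ is proportional to $F$ by the Hodge index theorem. ∎

A fibration whose class $F$ is invariant is preserved by $f$, because $f^*F\cdot F=0$. Conversely, if $f$ preserves a fibration, then $f^*F=(\deg\phi)F$ and $f_*F=(\lambda^2/\deg\phi)F$. Both factors are at most $\lambda_1$, so both equal $\lambda$. Thus $F$ is invariant, and $f$ has degree $\lambda>1$ on the base and on the general fibre. In particular the genus is $0$ or $1$.

## 4. Galois closures of the iterates

**Theorem 4.1.** *Let $f$ be a dominant rational surface map with $\lambda_2>\lambda_1$. Suppose that no $Z_n$ is of general type. Then $f$ preserves a fibration, or it is a quotient of an endomorphism of $\mathbb G_m^2$ or of an abelian surface.*

*Proof.* Put $L=\mathbb C(X)$ and extend $f^*$ to an automorphism $\sigma$ of $\overline L$. A subfield of $L$ of transcendence degree one that is mapped into itself by $\sigma$ defines an invariant fibration.

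Let $L_n=\sigma^{-n}L$, and let $M_n=\mathbb C(Z_n)$ be the Galois closure of $L_n/L$. Put $M=\bigcup M_n$, $G=\operatorname{Gal}(M/L)$ and $G_1=\operatorname{Gal}(M/L_1)$. The field $\sigma^{-1}M_n$ is the Galois closure of $L_{n+1}/L_1$, so it lies in $M_{n+1}$. Hence $\psi(\gamma)=\sigma\gamma\sigma^{-1}$ defines a continuous surjective homomorphism $\psi:G_1\to G$.

**Lifting principle.** *Let $G'\subset G$ be an open subgroup with $\psi(G'\cap G_1)\subset G'$, and put $L'=M^{G'}$. Then $\sigma L'\subset L'$. The resulting lift of $f$ has the same field $M$, and its group is $G'$.*

Indeed, the hypothesis gives $\sigma^{-1}L'\subset L'L_1$. Since $[\sigma^{-1}L':L_1]=[L':L]\ge[L'L_1:L_1]$, the two fields are equal. So $\sigma L'\subset L'$, and by induction $\sigma^{-n}L'=L'L_n$. Comparing degrees shows that $L'$ and $L_n$ are linearly disjoint over $L$. Every $L$-conjugate of $L_n$ is therefore an $L'$-conjugate, which proves the principle.

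The Kodaira dimension $\kappa\le1$ of $Z_n$ and the dimension $a$ of its Albanese image are nondecreasing in $n$. They are thus constant for $n\ge n_0$. By the classification of surfaces there are four cases.

**Case 1: $\kappa=1$ or $a=1$.** Use the Iitaka fibration if $\kappa=1$, and the Albanese fibration otherwise. Let $\Omega_n\subset\overline L$ be the algebraic closure of the function field of its base. Functoriality for the two inclusions $M_n,\sigma^{-1}M_n\subset M_{n+1}$ gives $\Omega_n=\Omega_{n+1}=\sigma^{-1}\Omega_n$. The field $\Omega_n\cap M_n$ is stable under the finite group $\operatorname{Gal}(M_n/L)$. So $\Omega_n\cap L$ has transcendence degree one, and $f$ preserves a fibration.

**Case 2: the $Z_n$ are birational to abelian surfaces.** The space of holomorphic $1$-forms of $Z_n$ is independent of $n\ge n_0$ and is stable under $\sigma$. Let $G'$ be the kernel of the action of $G$ on this space. It is open and normal, and it satisfies the lifting principle. It acts on the abelian model of $Z_{n_0}$ by translations, so $M^{G'}$ is the function field of an abelian surface. Thus $f$ is a quotient of an endomorphism of that surface.

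**Case 3: the $Z_n$ are birational to K3 or Enriques surfaces.** Finite automorphism groups of such surfaces have bounded order. For K3 surfaces they embed in $GL_{22}(\mathbb Z)$, and for Enriques surfaces one passes to the K3 cover. This contradicts $[M_n:L]\ge\lambda_2^n$.

**Case 4: the $Z_n$ are rational.** By Serre [Se, Theorem 5.3], every finite subgroup of $\operatorname{Bir}(\mathbb P^2)$ has a normal abelian subgroup of uniformly bounded index. By compactness, $G$ has an open abelian subgroup.

The elements of $G$ with open centralizer form an open normal subgroup $G'$. It satisfies the lifting principle because $\psi$ maps open subgroups to open subgroups. The group $G'$ is generated by an open abelian subgroup and finitely many elements with open centralizers, so its centre $G''$ is open. The centre is normal in $G$. A surjective homomorphism maps central elements to central elements, so the lifting principle applies again, to $G''\subset G'$.

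We obtain a finite Galois extension $L'=M^{G''}$ of $L$, with group $\Gamma$, and a lift $g$ of $f$ such that $M=\bigcup\sigma^{-n}L'$ is abelian over $L'$. In particular every $g^n$ is Galois. By Castelnuovo's theorem, we may regard $g$ as a map of $\mathbb P^2$. It has the same dynamical degrees as $f$.

*Step 1. Only finitely many plane curves are branch divisors of iterates of $g$.*

Let $\Sigma$ be the finite set of plane curves that are images under $g$ of exceptional divisors. Each curve in question lies in the forward orbit of a ramified divisor of $g$. The first plane curve in that orbit, after the initial term, is a branch curve of $g$ or belongs to $\Sigma$. So it suffices to show that the orbit $C_j=g^j(C)$ of a branch curve $C$ of an iterate $g^k$ contains only finitely many plane curves.

Suppose it contains infinitely many. Then the $C_j$ are distinct. Since $g$ contracts only finitely many curves, almost all $C_j$ are plane curves. As $g^n$ is Galois, $m_{g^n}(E)$ depends only on $g^n(E)$. Multiplicativity of ramification indices then shows that every element of $g^{-j}(C_j)$ is a branch divisor of $g^k$.

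Assume that for infinitely many $j$ there is $C_j'\ne C_j$ with $g(C'_j)=C_{j+1}$. The backward orbits of the $C'_j$ are pairwise disjoint. For almost all such $j$, neither $C_{j+1}$ nor any member of this backward orbit lies in $\Sigma$, so the backward orbit consists of plane curves. Each of these orbits contains a branch curve of $g^k$. This is impossible, since $g^k$ has finitely many branch curves in the plane.

So for large $j$ we have $g^{-1}(C_{j+1})=\{C_j\}$, and $C_j$ is unramified. Then $r_{g^n}(C_j)=\lambda_2^n$, contradicting (2.1) and $\lambda_2>\lambda_1$.

*Step 2. A map to a torus.*

The group $\Lambda=L'^*/\mathbb C^*$ is free on the irreducible curves of $\mathbb A^2$. Fix a prime $q\mid\lambda_2$ and put
$$\Pi=\{u\otimes q^{-k}:\ u^{1/q^k}\in M\}\subset\Lambda\otimes\mathbb Q_q/\mathbb Z_q .$$
This group is infinite by Kummer theory, and it is stable under $\sigma$ and $\Gamma$. By Step 1 it lies in $\Lambda_0\otimes\mathbb Q_q/\mathbb Z_q$, where $\Lambda_0$ is spanned by finitely many curves. So it contains a copy of $\mathbb Q_q/\mathbb Z_q$.

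It follows that the largest subspace $V\subset\Lambda\otimes\mathbb Q_q$ mapping into $\Pi$ is nonzero and lies in $\Lambda_0\otimes\mathbb Q_q$. Let $W\subset\Lambda\otimes\mathbb Q$ be the smallest subspace with $V\subset W\otimes\mathbb Q_q$. Both $V$ and $W$ are stable under $\sigma$ and $\Gamma$.

A basis $u_1,\dots,u_s$ of $W\cap\Lambda$ gives a $\Gamma$-equivariant map $u:\mathbb P^2\dashrightarrow\mathbb G_m^s$ with $u\circ g=\tau\circ u$, where $\tau$ is an isogeny followed by a translation. If the image of $u$ is a curve, the $\Gamma$-invariants of its function field define an invariant fibration for $f$.

Otherwise consider the Gauss map $\mathbb P^2\dashrightarrow\operatorname{Gr}(2,s)$, which sends a point to the image of $(d\log u_1,\dots,d\log u_s)$. It is $\Gamma$-equivariant, and it semiconjugates $g$ to an automorphism of the Grassmannian. Since $\lambda_2>1$, it is not generically finite. If its image is a curve, $f$ again preserves a fibration. If it is constant, then $s=2$, because residues show that the $d\log u_i$ are linearly independent over $\mathbb C$.

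*Step 3. The case where $u$ dominates $\mathbb G_m^2$.*

Let $X^\circ$ be the normalization of $\mathbb G_m^2$ in $L'$. Then $g$ is a finite endomorphism of $X^\circ$. Since $\tau$ is étale, the ramification divisors satisfy $R_g+g^*R_u=R_u$.

If $R_u\ne0$, then $g^{-1}$ permutes its components, and $g^{k*}C=C$ for some component $C$ and some $k\geq1$. This gives $r_{g^{kn}}(C)=\lambda_2^{kn}$, contradicting (2.1) on a model containing $C$. So $R_u=0$. By purity, $X^\circ$ is a connected finite étale cover of $\mathbb G_m^2$, hence a torus. Thus $f$ is a quotient of the torus endomorphism $g$. ∎

## 5. Proof of Theorem A

Theorem A follows from Propositions 5.1, 5.2 and 5.3.

### 5.1. The fibration

Suppose $f$ is a quotient of $\tau:\mathcal A\to\mathcal A$, and let $J$ be the linear part of $\tau$ on the Lie algebra. Then $\deg_Hf^n\asymp\|J^n\|^k$ and $\lambda_2=|\det J|^k$, where $k=1$ for the torus and $k=2$ for an abelian surface. Resonance means that the two eigenvalues of $J$ have equal modulus. The map $f$ is then bounded exactly when $J$ is diagonalizable.

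**Proposition 5.1.** *An unbounded resonant map preserves a unique fibration.*

*Proof.* Uniqueness holds because all invariant classes are proportional. Take $\theta$ from Proposition 3.1, so that $\theta^2=0$. If $K\cdot\theta<0$, apply Lemma 3.3.

If $K\cdot\theta=0$, then by Proposition 3.2 and Theorem 4.1 we may assume that $f$ is a quotient of some $\tau$. Here $J$ is not diagonalizable. The nilpotent part of its action on $H_1(\mathcal A,\mathbb Q)$ is a rational polynomial in that action. So a multiple of it is a nonzero nilpotent endomorphism of $\mathcal A$ commuting with $J$. The cosets of the identity component of its kernel form a $\tau$-invariant fibration.

Since $\tau$ is unbounded, the class of this fibration is proportional to $\pi^*\theta$. Hence the Galois group of $\pi$ preserves the fibration, and it descends to $X$. ∎

For the rest of this section, $f$ preserves a fibration over $B$ with class $F$. The space $\mathcal H=F^\perp/\mathbb RF$ is a Hilbert space for $\|\alpha\|^2=-\alpha^2$. The operator $T$ induces an isometry $U$ of $\mathcal H$, not necessarily surjective. Choose a class $S$ with $S\cdot F=1$, and put
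$$w=TS-S,\qquad w_n=T^nS-S=\sum_{j<n}U^jw\in\mathcal H .$$
Since $H-(H\cdot F)S\in F^\perp$, we have
$$2\lambda^{-n}\deg_Hf^n-2H^2=\|T^nH-H\|^2=\|(H\cdot F)w_n+O(1)\|^2 .\tag{5.1}$$

### 5.2. Genus one

**Proposition 5.2.** *If the fibration has genus $1$, then $f$ is conjugate to a finite endomorphism of a normal projective surface. If in addition $f$ is unbounded, then $\deg_Hf^n\sim cn^2\lambda^n$ with $c>0$, and $f$ is a quotient of an endomorphism of an abelian surface.*

*Proof.* The Jacobians of the fibres over $b$ and $\phi(b)$ are isogenous, so $(j,j\circ\phi)$ factors through a modular curve $X_0(N)$. Its two projections to the $j$-line have equal degree. Hence $\deg j=\lambda\deg j$, and $j$ is constant.

There is therefore a Galois cover $B'\to B$, with group $\Gamma$, over which the fibration is birational to $B'\times E_0$ for an elliptic curve $E_0$. Rational maps from smooth surfaces to $E_0$ are morphisms, so $\Gamma$ acts regularly. Put $Y=(B'\times E_0)/\Gamma$.

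For a suitable finite cover $B''\to B'$, the map $f$ lifts to a morphism $B''\times E_0\to B'\times E_0$. It has degree $\lambda$ on every fibre, so it is finite. Both projections of the graph of $f$ in $Y\times Y$ are thus finite. Since $Y$ is normal, $f$ is a finite endomorphism of $Y$.

Suppose $f$ is unbounded, and choose $S\in N^1(Y)_{\mathbb R}$. Then $w$ lies in a $U$-stable subspace of dimension $\dim N^1(Y)_{\mathbb R}-2$. So $w_n=nv+O(1)$ for some vector $v$, and $v\ne0$ by (5.1). This gives the asymptotic formula and shows that $Y$ has Picard number at least $3$.

The surface $Y$ has quotient singularities, and $K_Y\equiv tF$ for some $t$. The ramification divisor of $f$ satisfies $R_f\equiv t(1-\lambda)F$. So $t\le0$ and $R_f$ is vertical.

Suppose $t<0$. The cone theorem and the bound on the Picard number give an irreducible curve $C$ with $C^2<0$ and $F\cdot C>0$. Since $f_*$ is injective on $N^1(Y)_{\mathbb R}$, every component of $f^{-n}(f^n(C))$ is numerically a positive multiple of $C$, and hence equals $C$. As $C$ is horizontal, it is unramified for $f^n$, so $f^{n*}(f^n(C))=C$. Then $F\cdot C=\lambda^nF\cdot f^n(C)\ge\lambda^n$ for all $n$, which is absurd. So $K_Y\equiv0$.

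Let $\Gamma_1$ be the kernel of the linear part $\Gamma\to\operatorname{Aut}(E_0,0)$, and put $Y_1=(B'\times E_0)/\Gamma_1$. An element of $\Gamma_1$ that fixes a point fixes its fibre pointwise. Conversely, every element of $\Gamma$ that fixes a curve pointwise lies in $\Gamma_1$. So $Y_1$ is smooth and $Y_1\to Y$ is étale in codimension one. Thus $K_{Y_1}\equiv0$. All reduced fibres of $Y_1$ are elliptic curves, so its Euler number is zero. Hence $Y_1$ is abelian or bielliptic, and it is abelian because its Picard number is at least $3$.

Finally, $B'/\Gamma_1\to B$ is the minimal cover trivializing the local system $H^1(\text{fibre},\mathbb Q)$. The map $f$ identifies this local system with its pull-back by $\phi$. So $\phi$ lifts to $B'/\Gamma_1$, and $f$ lifts to $Y_1$. ∎

### 5.3. Genus zero

**Proposition 5.3.** *If the fibration has genus $0$, then either $f$ is bounded or $\deg_Hf^n\sim cn\lambda^n$ with $c>0$.*

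*Proof.* Work on $Y=B\times\mathbb P^1$ with $S=[B\times\mathrm{pt}]$, and put $u_n=T^nS\cdot S=\frac12\|w_n\|^2$. We have $(T^nS)_Y=S+u_nF$, so $S+u_nF-T^nS$ is effective. Applying $T^m$ and intersecting with $S$ gives $u_{n+m}\le u_n+u_m$. Hence $u_n/n$ converges. By (5.1), it suffices to assume $\|w_n\|^2=o(n)$ and prove that $w_n$ is bounded.

The $e_p$ with $p/Y$ form an orthonormal basis of $\mathcal H$, and $w$ is a finite combination of them. Grouping them by fibres gives $\mathcal H=\bigoplus_{b\in B}\mathcal H_b$.

Call $b$ *special* if its backward orbit under $\phi$ is finite. There are at most two special points, and none unless $B=\mathbb P^1$. After replacing $f$ by $f^2$, each is totally invariant. Each special $\mathcal H_b$ is then $U$-stable, and so is the sum $\mathcal H'$ of the others. We treat these summands separately.

*The summand $\mathcal H'$.* Let $p$ lie over a non-special point $b$. The local degree $d_n$ of $\phi^n$ at $b$ is $O((\eta\lambda)^n)$ for some $\eta<1$, because $b$ does not land on a totally ramified cycle. For any $p'$, the part of $f^{n*}e_{p'}$ over $b$ lies between $0$ and $d_n$ times the fibre. Writing $e_p$ as a difference of ample classes, we get $\langle U^ne_{p'},e_p\rangle=O(\eta^n)$.

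So for the component $w'\in\mathcal H'$ of $w$, the numbers $\gamma_k=\langle U^{|k|}w',w'\rangle$ decay exponentially. Therefore
$$\|w'_n\|^2=\sum_{|k|<n}(n-|k|)\gamma_k=n\sum_{k\in\mathbb Z}\gamma_k+O(1).$$
Being $o(n)$, this is bounded.

*A special summand $\mathcal H_b$.* Choose a Böttcher coordinate $x$ at $b$, so that $f^n=(x^{\lambda^n},g_n(x,y))$. We use the associated non-Archimedean skew product $\Phi$ of [B1, B2] on the Berkovich line over the completed Puiseux field. It is the degree $\lambda$ rational map $g_1$, followed by the homeomorphism induced by $x\mapsto x^{1/\lambda}$.

Let $\mathbb H$ be the complete metric tree of non-classical points [BR], and let $\zeta_0$ be the Gauss point. Normalize the metric so that $d(\zeta_0,\zeta(0,|x|^t))=t$ for $t\geq0$. The map $g_1$ is $\lambda$-Lipschitz, and the second map divides distances by $\lambda$. So $\Phi$ is $1$-Lipschitz. Put $t_n=d(\zeta_0,\Phi^n\zeta_0)$.

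Write $g_n=P/Q$ with $P,Q$ coprime of bidegree $(\lambda^nu_n,\lambda^n)$, and put $W=P_yQ-PQ_y$. We claim that
$$\lambda^nt_n=d(\zeta_0,g_n\zeta_0)=\operatorname{ord}_xW\le2\lambda^nu_n.\tag{5.2}$$
Only the middle equality needs proof. Both sides are unchanged when we postcompose with a matrix invertible over the valuation ring. So we may assume that $g_n=x^th$, where $t\ge0$ and $h$ has nonconstant reduction. The reduction of $h_y$ is nonzero in characteristic zero, so both sides equal $t$. In particular $t_n=o(n)$.

Next we show that $\Phi$ has a fixed point in $\mathbb H$. Order $\mathbb H$ with root $\zeta_0$, and consider the closed set $A=\{\xi:\xi\le\Phi\xi\}$, which contains $\zeta_0$. If $\xi\in A$, the first half of the segment $[\xi,\Phi\xi]$ lies in $A$. So if there is no fixed point, $A$ has no maximal element. By completeness, a maximal chain in $A$ is then unbounded, and it runs along the ray $\xi(t)$ from $\zeta_0$ to a classical point $a$.

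For large $t$ we have $\Phi\xi(t)=\xi'(kt/\lambda+c)$, where $\xi'$ is the ray to $\Phi(a)$ and $k\le\lambda$ is the local degree of $g_1$ at $a$. Since $\xi(t)<\Phi\xi(t)$ for arbitrarily large $t$, we must have $\xi'=\xi$, $k=\lambda$ and $c>0$. Then $t_n\ge cn-O(1)$, a contradiction. So there is a fixed point, and $t_n$ is bounded.

Let $E$ be the fibre $x=0$, and put $\nu_n=\lambda^{-n}f^n_*\operatorname{ord}_E$. For $p$ over $b$,
$$\langle U^{*n}w_n,e_p\rangle=(S-T^nS)\cdot T^ne_p=S\cdot T^ne_p=\nu_n(e_p)\in[0,1].$$
The sum $\sum_p\operatorname{ord}_{f^n(E)}(e_p)$ is the discrepancy of $f^n(E)$ over $Y$. The Jacobian of $f^n$ vanishes to order $\lambda^n-1+\operatorname{ord}_xW$ along $E$. The Jacobian formula and (5.2) therefore give $\sum_p\nu_n(e_p)\le1+t_n$. Hence, if $w^b$ is the component of $w$ in $\mathcal H_b$,
$$\Big\|\sum_{j=1}^nU^{*j}w^b\Big\|^2=\|U^{*n}w^b_n\|^2\le1+t_n=O(1).$$

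We finish with Gordin's martingale decomposition. A weak limit $v$ of the Cesàro means of $\sum_{j=0}^nU^{*j}w^b$ satisfies $w^b=v-U^*v$. Put $z=v-UU^*v\in\ker U^*$. Then $w^b=z+(U-1)U^*v$, and the vectors $U^jz$ are pairwise orthogonal. So $\|w_n^b\|=\sqrt n\,\|z\|+O(1)$. Our assumption forces $z=0$, and $w^b_n$ is bounded. ∎

## 6. Proof of Theorem B

Let $f$ be bounded. We first reduce to the following statement.

**Proposition 6.1.** *If there is an invariant class $\theta$ with $\theta^2>0$ and $K\cdot\theta<0$, then $f$ is conjugate to a finite endomorphism of a normal projective surface.*

*Proof of Theorem B from Proposition 6.1.* Take $\theta$ from Proposition 3.1. If $K\cdot\theta<0$, the proposition applies. If $K\cdot\theta=0$, Theorem 4.1 leaves four possibilities.

- If $f$ preserves a genus $1$ fibration, use Proposition 5.2.
- If $f$ preserves a genus $0$ fibration, then $K\cdot F=-2$, and Proposition 6.1 applies to $\theta+F$.
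- If $f$ is a quotient of an endomorphism of an abelian surface $\mathcal A$, then $f$ is a finite endomorphism of the quotient of $\mathcal A$ by the Galois group.
- If $f$ is a quotient of a torus endomorphism $\tau$, we can conjugate away the translation, since $1$ is not an eigenvalue of $J$. Unless $\tau$ is irrational, $J^k=\lambda^kI$ for some $k\ge1$. In that case let $F$ be the class of a coordinate fibration. The class $\alpha=\pi_*\sum_{j<k}\lambda^{-j}\tau^j_*F$ is invariant, and $K\cdot\alpha<0$ by Lemma 2.1(b). Apply Proposition 6.1 to $\theta+\alpha$.

Now suppose that $f$ is a finite endomorphism of a normal projective surface $Y$. The powers of $T$ on $N^1(Y)_{\mathbb R}$ are bounded isometries, so their closure is a compact group preserving the nef cone. Averaging an ample class gives an ample eigenclass.

Finally, such an $f$ is not a quotient of an irrational monomial map $\tau$. Otherwise $\tau$ would be a finite endomorphism of the normalization $Y'$ of $Y$ in $\mathbb C(x,y)$. The nonzero vectors $(\operatorname{ord}_Cx,\operatorname{ord}_Cy)$, for curves $C\subset Y'$, would span a finite nonempty set of rays stable under $J$. An irrational monomial map has no such set. ∎

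It remains to prove Proposition 6.1. Call a set $\mathcal Q$ of prime divisors *admissible* if:

1. $f^{-1}(\mathcal Q)=\mathcal Q$;
2. $\mathcal Q$ differs from the set of curves on $X$ by finitely many elements;
3. $\mathcal Q$ contains a divisor ramified for $f$.

We will find an admissible set which is exactly the set of curves on a normal projective surface.

### 6.1. Admissible sets exist

Take $H$ very ample, and write $\theta=\theta_X-\sum a_pe_p$. Then $\sum a_p<\infty$. Put $\rho=\rho_\theta$ and $\mathcal P=\{E:\rho(E)>0\}$. By (3.2), $f^{-1}(\mathcal P)=\mathcal P$. By Proposition 3.2(b), $\mathcal P$ contains a ramified divisor $E_*$.

**Almost all curves on $X$ lie in $\mathcal P$.** Choose $\varepsilon>0$ such that $\theta-\varepsilon H$ has positive square and positive degree. Choose $Y$ dominating $X$ with $\sum_{p/Y}a_p<\varepsilon$. The class $\theta_Y-\varepsilon H$ is big, so it is nonnegative on all but finitely many curves. A curve $C\subset X$ has all its multiplicities at most $H\cdot C$. So, with finitely many exceptions,
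$$\rho(C)\ge\Big(\varepsilon-\sum_{p/Y}a_p\Big)H\cdot C>0 .$$

For exceptional $E$, put $\delta(E)=\sum_{p/X}\operatorname{ord}_E(e_p)$. Summing (2.2) over the divisors $e_p$ gives
$$\sum_{E\text{ exceptional}}\delta(E)\rho(E)\le\sum a_p<\infty.\tag{6.1}$$
Let $D$ be an effective Cartier divisor with nef class, and let $D_X$ be its push-forward to $X$. Then $D\le D_X$, so for exceptional $E$,
$$\operatorname{ord}_ED\le\sum_{p/X}\operatorname{mult}_p(D_X)\operatorname{ord}_E(e_p)\le\delta(E)\,H\cdot D.\tag{6.2}$$

Fix $E\in\mathcal P$, and choose an effective ample divisor $C$ on $X$ with $\operatorname{ord}_EC\ge1$. Since $f$ is bounded, $f^n_*C$ and $f^{n*}C$ have degree at most $c\lambda^n$ for some constant $c$.

**Forward orbits.** If $E_n=f^n(E)$ is exceptional, (6.2) gives
$$r_{f^n}(E)\le\operatorname{ord}_{E_n}f_*^nC\le c\lambda^n\delta(E_n).$$
By (3.2), $\delta(E_n)\rho(E_n)\ge\rho(E)/c$. By (6.1), the forward orbit of $E$ contains only finitely many exceptional divisors.

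Only finitely many curves of $X$ are contracted by $f$. Hence only finitely many exceptional members of $\mathcal P$ have a curve of $X$ in their backward orbit.

**Backward orbits.** Suppose that $E$ and all its iterated preimages are exceptional. For $E'\in f^{-n}(E)$, (6.2) gives $m_{f^n}(E')\le\operatorname{ord}_{E'}f^{n*}C\le c\lambda^n\delta(E')$. Using (3.2) again,
$$\sum_{E'\in f^{-n}(E)}\delta(E')\rho(E')\ \ge\ \frac{\rho(E)}{c\lambda^{2n}}\sum_{E'\in f^{-n}(E)}m_{f^n}(E')\,r_{f^n}(E')=\frac{\rho(E)}c .$$
By (6.1), the sets $f^{-n}(E)$ are not pairwise disjoint, so $E$ is periodic. The same applies to each iterated preimage of $E$. Therefore the cycle of $E$ is totally invariant.

Remove all such cycles from $\mathcal P$, except the one containing $E_*$ if there is one. The resulting set is admissible.

### 6.2. The boundary is a forest

Given an admissible $\mathcal Q$, choose a model $Y$ containing all members of $\mathcal Q$, on which the finitely many other curves form a simple normal crossing divisor $D$.

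**Lemma 6.2.** *A finite-dimensional $f^*$-stable space of rational $2$-forms without poles along $\mathcal Q$ is zero.*

*Proof.* The map $f^*$ is bijective on this space. So a nonzero member $\omega$ satisfies $\operatorname{ord}_E\omega\ge m_{f^n}(E)-1$ for all $E\in\mathcal Q$ and all $n$. Take $E\in\mathcal Q$ ramified. If $E$ is periodic, this lower bound tends to infinity. If not, $\omega$ vanishes along the infinitely many iterated preimages of $E$, all of which are curves on $Y$. Both are impossible. ∎

The space $H^0(K_Y+D)$ consists of the forms that are regular along $\mathcal Q$ and have at most a simple pole along every prime divisor. It is $f^*$-stable, hence zero. By adjunction and duality, $H^1(\mathcal O_Y)\to H^1(\mathcal O_D)$ is surjective. So $\operatorname{Pic}^0(D)$ is compact, and the dual graph of $D$ is a forest.

Let $\mathcal C$ be the space of Cartier divisors with coefficient zero along every member of $\mathcal Q$. It is spanned by the components of $D$ and the $e_p$ with $p/Y$. It is stable under $f^*$ and $f_*$.

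For a connected component $D_0$ of $D$, let $\mathcal V(D_0)$ be the inverse limit of the dual trees of its total transforms. We use its standard valuative description (see [FJ1, Chapter 6] and [GR]).

- It is a compact real tree. Its points are, up to scaling, the real valuations centred on $D_0$ and the semivaluations given by curve branches that meet $D_0$ but are not contained in it.
- Its topology is defined by the functions $\nu(C)/\nu(D_0)$ for $C\in\mathcal C$.
- For effective $N\in\mathcal C$ with connected support, the set $\{\nu(N)>0\}$ is connected.
- Points with $\sum_p\nu(e_p)^2<\infty$ are real valuations.

### 6.3. Totally invariant valuations

Following the eigenvaluation method of Favre and Jonsson [FJ2, FJ3], we will enlarge $\mathcal Q$ using fixed points in these trees.

**Lemma 6.3.** *Let $\nu$ be a real valuation that is nonzero on $\mathcal C$. Suppose that $f_*\nu=\lambda\nu$ and that $\nu(f_*C)=\lambda\nu(C)$ for all $C\in\mathcal C$. Then one of the following holds.*

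- *$\nu$ is proportional to $\operatorname{ord}_E$, where $f^{-1}(E)=\{E\}$.*
- *$\nu$ is monomial, with rationally independent weights, at a crossing of two curves $E_1,E_2\notin\mathcal Q$ on a model dominating $Y$. Every sufficiently close pair of rational weights defines a prime divisor $E$ with $f^{-2}(E)=\{E\}$.*

*Proof.* Suppose that $\mu\ne\nu$ is a valuation with $f_*\mu=f_*\nu$. The two are inequivalent, so some rational function $u$ has $\mu(u)>0>\nu(u)$. Choose an effective integral $C_1\in\mathcal C$ with $\nu(C_1)>0$, and put
$$C=\min\big(f^*C_1,\ \max(\operatorname{div}u,0)\big)\in\mathcal C .$$
Then $C\ge0$ and $\mu(C)>0=\nu(C)$. But
$$\mu(C)\le\mu(f^*f_*C)=\lambda\nu(f_*C)=\lambda^2\nu(C)=0,$$
a contradiction. So $\nu$ is the only extension of its restriction to $f^*\mathbb C(X)$. This settles the divisorial case.

Otherwise the residue field of $\nu$ is $\mathbb C$. Let $\Delta$ be its value group. By Ostrowski's theorem there is no defect in residue characteristic zero, so $\lambda^2=[\Delta:\lambda\Delta]$. If $\Delta$ had rational rank one, $\lambda$ would be an integer and this index would be at most $\lambda$. So $\Delta$ has rational rank two. After enough blow-ups, $\nu$ is then monomial in coordinates $(x,y)$ at a crossing of two curves exceptional over $Y$ [FJ1].

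We have $f^2_*\nu=\lambda^2\nu$ with $\lambda^2\in\mathbb Z$. Since the weights are independent, the initial terms of $f^{2*}x$ and $f^{2*}y$ are constant multiples of $x^{\lambda^2}$ and $y^{\lambda^2}$. For a monomial valuation $\mu$ with nearby weights, these initial terms and the centre of $f^2_*\mu$ do not change. Hence $f^2_*\mu=\lambda^2\mu$.

If the weights are rational, the corresponding divisor $E$ has ramification index $\lambda^2$ under $f^2$, and $f^2$ acts on it by $z\mapsto cz^{\lambda^2}$. Thus $m_{f^2}(E)\,r_{f^2}(E)=\lambda^4$, the full topological degree. So $f^{-2}(E)=\{E\}$. ∎

If $f^{-k}(E)=\{E\}$, then the $f$-orbit of $E$ is finite and totally invariant. Adding it to $\mathcal Q$ preserves admissibility.

### 6.4. Making the boundary negative semidefinite

Suppose that $\mathcal C^+=\{C\in\mathcal C:\ C^2>0,\ C\cdot H>0\}$ is nonempty. Let $\mathcal N$ be the set of its effective members with connected support.

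Let $C\in\mathcal C^+$ have rational coefficients. On a suitable model, $C=C_+-C_-$ with $C_\pm$ effective and disjoint. If $C_-^2>0$, then $C\cdot C_-=-C_-^2<0$, contradicting the Hodge index theorem. So $C_+^2\ge C^2>0$, and some connected component $N$ of $C_+$ lies in $\mathcal N$. Note that $\nu(N)>0$ implies $\nu(C)>0$.

Any two members of $\mathcal N$ have positive intersection, so their supports meet. They therefore all lie over one component $D_0$, and the connected sets $\{\nu(N)>0\}\subset\mathcal V(D_0)$ meet pairwise. By Helly's property for trees and compactness,
$$\mathcal V^+=\bigcap_{N\in\mathcal N}\overline{\{\nu(N)>0\}}$$
is a nonempty compact subtree. By the previous paragraph, its members are nonnegative on $\mathcal C^+$. They are then positive there, since the cone is open in each finite-dimensional subspace. Conversely, any $\nu$ that is positive on $\mathcal C^+$ lies in $\mathcal V^+$.

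Let $\overline{\mathcal C}$ be the closure of the image of $\mathcal C$ in the Picard–Manin space. It is a Lorentzian subspace. A linear form that is positive on $\mathcal C^+$ vanishes on numerically trivial divisors. By self-duality of the Lorentz cone, each $\nu\in\mathcal V^+$ is given on $\mathcal C$ by intersection with a unique nonzero class $Z_\nu\in\overline{\mathcal C}$, and $Z_\nu^2\ge0$. In particular $\sum\nu(e_p)^2<\infty$, so $\nu$ is a real valuation.

Since $f^*\mathcal C^+\subset\mathcal C^+$, the map $f_*$ acts continuously on $\mathcal V^+$. Compact trees have the fixed point property, so $f_*\nu=c\nu$ for some $\nu\in\mathcal V^+$ and $c>0$. Then $f_*Z_\nu=cZ_\nu$. As $Z_\nu\cdot\theta\ne0$, we get $c=\lambda$. By (3.1), also $f^*Z_\nu=\lambda Z_\nu$. Thus Lemma 6.3 applies to $\nu$.

We claim that it yields a divisor $E$ with $\operatorname{ord}_E\in\mathcal V^+$. This is clear if $\nu$ is divisorial. Otherwise, the numerically trivial members of $\mathcal C$ form a rational subspace killed by $\nu$. Since the weights are independent, $\operatorname{ord}_{E_1}$ and $\operatorname{ord}_{E_2}$ kill it too. They are therefore represented by rational classes $Z_1,Z_2$ on the model $Y'$ of Lemma 6.3. The monomial valuation $\mu$ with weights $(s,t)$ is represented by
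$$Z_\mu=sZ_1+tZ_2-\sum_{p/Y'}\mu(e_p)e_p .$$
The Euclidean algorithm gives $\sum\mu(e_p)^2=st$, so $Z_\mu^2=(sZ_1+tZ_2)^2-st$. This rational quadratic form is nonnegative at the weights of $\nu$. Unless it vanishes identically, it has no double root of irrational slope. So it is nonnegative on at least one side of those weights. Nearby rational weights on that side give points of $\mathcal V^+$, proving the claim.

Add the orbit of $E$ to $\mathcal Q$. Since $\operatorname{ord}_E>0$ on $\mathcal C^+$, the new space $\mathcal C$ is negative semidefinite.

### 6.5. Making the boundary negative definite

Choose $Y$ and $D$ for the new set $\mathcal Q$. Let $D_1,\dots,D_k$ be the connected components of $D$ that are not negative definite. By Perron–Frobenius, the kernel of the form on $\mathcal C$ is $\bigoplus\mathbb RN_i$, where $N_i$ is effective and nef with support $D_i$.

The divisors $f^*N_i$ lie in this kernel and have disjoint supports. So $f^*$ permutes the rays $\mathbb R_+N_i$. For this subsection, replace $f$ by an iterate fixing each ray. Pairing with $\theta$ then gives $f^*N_i=\lambda N_i$.

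Fix $i$ and put $N=N_i$. The prime divisors over $D_i$ form a totally invariant set. So the summand $\mathcal C_i\subset\mathcal C$ of divisors supported over $D_i$, and the complementary summand of divisors supported elsewhere, are stable under $f^*$ and $f_*$. Let $\mathcal H_i$ be the completion of $\mathcal C_i/\mathbb RN$ for $\|C\|^2=-C^2$. Then $T$ induces an isometry $U$ of $\mathcal H_i$, and $T^\dagger$ induces its adjoint.

Normalize the points of $\mathcal V(D_i)$ by $\nu(N)=1$, and define linear forms on $\mathcal C_i/\mathbb RN$ by
$$z_\nu(C)=\nu(C)-\frac{\theta\cdot C}{\theta\cdot N}.$$
On a model where $N=\sum b_jE_j$ and $C=\sum b_j\varphi_jE_j$, we have
$$-C^2=\sum_{j<l}b_jb_l(E_j\cdot E_l)(\varphi_j-\varphi_l)^2 .$$
This is the Dirichlet energy of $\nu\mapsto\nu(C)$ when the edge $E_jE_l$ has length $1/(b_jb_l)$. These lengths are compatible with blow-ups. It follows that $\|z_\nu-z_\mu\|^2$ is the path distance from $\nu$ to $\mu$. The points for which $z_\nu$ is bounded, namely those with $\sum\nu(e_p)^2<\infty$, form a complete metric tree.

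The map $\Phi=f_*/\lambda$ preserves this tree, and $z_{\Phi\nu}=U^*z_\nu$. So $\Phi$ is $1$-Lipschitz with bounded orbits. It therefore fixes the asymptotic centre $\nu$ of an orbit. Now $U^*z_\nu=z_\nu$ implies $Uz_\nu=z_\nu$. This says that $\nu(f_*C)=\lambda\nu(C)$ for $C\in\mathcal C_i$, and hence for all $C\in\mathcal C$.

Lemma 6.3 gives a prime divisor over $D_i$ that is totally invariant under an iterate. Add its orbit under the original map to $\mathcal Q$, for each $i$. The new space $\mathcal C$ meets $\bigoplus\mathbb RN_i$ only in $0$, so it is negative definite.

### 6.6. The holomorphic model

We now have an admissible $\mathcal Q$ for which $D$ is negative definite. By Grauert's criterion, $D$ can be contracted to give a normal compact Moishezon surface $\overline Y$. Its curves are exactly the members of $\mathcal Q$.

The space $H^0(\overline Y,K_{\overline Y})$ is finite-dimensional and consists of the rational $2$-forms regular along $\mathcal Q$. It vanishes by Lemma 6.2, so $H^2(\overline Y,\mathcal O)=0$ by duality. A normal compact Moishezon surface with $H^2(\mathcal O)=0$ is projective, by Brenton's criterion [Br].

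Finally, consider the normalized graph of $f$ over $\overline Y\times\overline Y$. A curve $E$ on it is contracted by the first projection exactly when $E\notin\mathcal Q$. It is contracted by the second exactly when $f(E)\notin\mathcal Q$. These conditions are equivalent, and no curve is contracted by both projections. So both projections are finite. The first is birational, hence an isomorphism by Zariski's main theorem. Thus $f$ is a finite endomorphism of $\overline Y$. This proves Proposition 6.1 and Theorem B. ∎
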